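# On blocks whose inertial quotient contains no reflection

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** In [30] Smith and Tyrer showed that if a perfect finite group $G$ has an abelian Sylow $p$-subgroup $P$, with $p$ odd and $|N_G(P):C_G(P)|=2$, then $P$ is cyclic. Much less is known about arbitrary blocks with an abelian defect group and a small inertial quotient. When this quotient has order 2, Usami [31] obtained a perfect isometry with the Brauer correspondent. When it acts freely on the defect group, Puig [25] obtained a stable equivalence.

**1.2.** Broué's conjecture [3] predicts a derived equivalence. It has recently been proved for cyclic hyperfocal subgroups by Hu, Zhang and Y. Zhou (see the introduction of [15]), and for $p=2$ and inertial quotients of prime order by Q. Zhou and Zhang [32]. Jiang, Zhang and Y. Zhou [17] treat blocks whose simple modules form one orbit under automorphisms. For odd $p$, as far as we know, the conjecture has remained open even for inertial quotients of order 2. For $p\ge7$ we settle this case and a much wider one, and we obtain Morita equivalences.

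**1.3.** Let $k$ be an algebraically closed field of characteristic $p$, let $G$ be a finite group, and let $b$ be a block of $kG$ with *abelian* defect group $P$. Choose a block $e$ of $kC_G(P)$ with $\mathrm{Br}_P(b)e=e$. The *inertial quotient* $E=N_G(P,e)/C_G(P)$ is a $p'$-subgroup of $\mathrm{Aut}(P)$. A Morita equivalence is *basic* if its bimodule has an endopermutation source. The block $b$ is *inertial* if it is basically Morita equivalent to its Brauer correspondent in $N_G(P)$ [27].

**1.4.** We call a nontrivial element $g\in E$ a *reflection* if $[P,g]$ is cyclic. We call it a *half Singer cycle* if $[P,g]$ can be identified with the additive group of a finite field, on which $g$ acts as multiplication by a generator of the group of nonzero squares.

**Theorem 1.5.** *Assume that $p\ge7$ and that $E$ contains neither a reflection nor a half Singer cycle. Then $b$ is inertial. In particular, Broué's conjecture holds for $b$.*

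**Corollary 1.6.** *For $p\ge7$, the block $b$ is inertial in each of the following cases.*

1. *$E$ acts on $P/\Phi(P)$ with determinant 1; for instance, $E$ is perfect.*
2. *$[P,E]$ is not cyclic, and $E$ acts freely on its nontrivial elements, with at least three orbits.*
3. *$[P,E]$ is not cyclic and $E$ has prime order.*

*Consequently, for $p\ge 7$, Broué's conjecture holds for all blocks with an abelian defect group and an inertial quotient of prime order.*

**1.7.** Neither exclusion in Theorem 1.5 can be dropped. The principal block of $\mathrm{PSL}_2(q)$ is not inertial when $p$ divides $q+1$, and there $E$ is generated by a reflection. It is not inertial when $q=p^n$ either, and there $E$ is generated by a half Singer cycle.

**1.8.** Puig and Y. Zhou [28] recognize a source algebra from the simple modules of the block and of its correspondents in centralizers, exploiting the fact that a simple module with trivial source behaves like a weight. Here the absence of reflections makes the simple modules of certain centralizer blocks conjugate, and this forces a subnormal subgroup containing $P$ to have an inertial block. We then return to $G$ by applying their idea to a fixed endopermutation source.

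**Theorem 1.9.** *Let $p$ be any prime, let $N$ be a subnormal subgroup of $G$ containing $P$, and let $n$ be a block of $kN$ with defect group $P$ such that $\mathrm{Br}_P(nb)\ne0$. If $n$ is inertial, then so is $b$.*

**1.10.** Theorem 1.9 is a tool, and it can also be deduced from work of Külshammer [20] and Y. Zhou [33]. The use of character degrees to detect nilpotent blocks in §4 follows Malle and Navarro [23]. Theorem 1.5 depends on the classification of finite simple groups, and we do not treat the primes 3 and 5. By [18], the equivalences lift to a complete discrete valuation ring of characteristic zero with residue field $k$.

## 2. Notation and quoted results

**2.1.** For $R\le P$, let $e_R$ be the block of $C_G(R)$ with $(R,e_R)\le(P,e)$. It has defect group $P$ and inertial quotient $C_E(R)$, and it is nilpotent exactly when $C_E(R)=1$. If $P/R$ is cyclic, the theory of cyclic blocks applied to $C_G(R)/R$ shows that $e_R$ has $|C_E(R)|$ simple modules. In that case every nontrivial $g\in C_E(R)$ is a reflection, because $[P,g]\cong P/C_P(g)$.

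**2.2.** Let $A=ikGi$ be a source algebra of $b$ associated with $(P,e)$. For $\varphi\in\mathrm{Aut}(P)$, let $A^\varphi$ be the space of fixed points of $P$ acting by $a\mapsto\varphi(u)au^{-1}$. A *proper trace* is a sum of relative traces from proper subgroups of $P$. We use the following facts [21, Ch. 6].

- **2.2.1.** $A$ is a free $kP$-module, and $A^P$ is spanned by $Pi$ and the proper traces.
- **2.2.2.** If $\varphi\in E$, then $A^\varphi$ contains a unit. Otherwise $A^\varphi$ consists of proper traces.
- **2.2.3.** A surjection of $A$-modules splits if it splits over $kP$.
- **2.2.4.** $\mathrm{Tr}_P^G(i)$ is invertible in $Z(kGb)$.

**2.3.** The block $b$ is inertial if and only if, as an interior $P$-algebra,
$$A\cong \mathrm{End}_k(V)\otimes k_*(P\rtimes\hat E),\tag{2.3.1}$$
where $V$ is an indecomposable endopermutation $kP$-module with vertex $P$ and $\hat E$ is a central extension of $E$ by $k^\times$ [27, §2]. Basic Morita equivalences preserve $P$, $E$ and $\hat E$ [26, §7]. Hence a block that is basically Morita equivalent to a block with normal defect group is inertial. Nilpotent blocks are inertial, and so are tensor products of inertial blocks.

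Inertial blocks remain inertial modulo a central subgroup $Z$. This is clear if $Z$ is a $p'$-group. If $Z$ is a $p$-group, it acts trivially on $V$, and the new source algebra is $k\otimes_{kZ}A$ [28, 3.10 and 5.12].

Finally, Puig proved the following [27, Theorem 3.13].

- **2.3.2.** *A block of a normal subgroup that is covered by an inertial block is inertial.*

**2.4.** We call $b$ *reduced* if it covers a unique block of each normal subgroup $X$ of $G$, and this block is nilpotent only if $X\le Z(G)O_p(G)$. By the Fong–Reynolds and Külshammer–Puig reductions, every block is basically Morita equivalent to a reduced one [1, §2].

**2.5.** Let $\mathbf M$ be a connected reductive group over $\mathbb F_q$ with Frobenius map $F$, where $p\nmid q$. Put $M=\mathbf M^F$, and let $d$ be the order of $q$ modulo $p$. We write $\mathcal E(M,p')$ for the union of the Lusztig series of semisimple $p'$-elements.

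Each $\chi\in\mathrm{Irr}(M)$ has a *degree polynomial*, defined from its multiplicities in the Deligne–Lusztig characters [13, §2.3]. Degree polynomials and the set $\mathcal E(M,p')$ are preserved by two kinds of operation:

- bijective endomorphisms of $\mathbf M$ that commute with $F$;
- multiplication by linear $p'$-characters of $M/[\mathbf M,\mathbf M]^F$.

We call a group generated by such operations *admissible*. It also acts on Brauer characters and on blocks.

**Theorem 2.6.** *Assume that $p\ge7$ and that $Z(\mathbf M)$ is connected. Let $B$ be a block of $M$ with abelian defect group $D$ and inertial quotient $I$, and put $\mathcal B=\mathrm{Irr}(B)\cap\mathcal E(M,p')$. Then $\mathcal B$ is a basic set for $B$. Moreover, there are a connected reductive group $\mathbf H$ over $\mathbb F_q$ and a unipotent $d$-cuspidal pair $(\mathbf K,\lambda)$ of $\mathbf H$ with the following properties.*

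1. *$\mathcal B$ is in bijection with the $d$-Harish-Chandra series of $(\mathbf K,\lambda)$, and the bijection multiplies all degree polynomials by one polynomial.*
2. *The pair $(D,I)$ is isomorphic to $\big(Z(\mathbf K)^F_p,\,W_{\mathbf H}(\mathbf K,\lambda)\big)$. In particular, $I$ is generated by reflections of $D$.*

The basic set is due to Geck and Hiss [12]. The passage to a unipotent block with the same Brauer category is due to Cabanes and Enguehard [7] and Enguehard [11, Theorem 1.4]. For unipotent blocks and their relative Weyl groups, see [4], [6, Theorem 4.4] and [19, Proposition 2.7].

## 3. Simple modules with a fixed source: the proof of Theorem 1.9

**Proposition 3.1.** *Assume that $A=S\otimes D$ as an interior $P$-algebra, where $S=\mathrm{End}_k(V)$ and $V$ is an indecomposable endopermutation module with vertex $P$. If $P$ acts trivially on every simple $D$-module, then $b$ is inertial.*

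The proof occupies 3.2–3.5.

**3.2.** Let $\varphi\in E$. Every simple $A$-module restricts to a multiple of $V$. By 2.2.2, $V$ is therefore $\varphi$-stable, so $S^\varphi$ contains a unit $s_\varphi$. We claim that $D^\varphi$ also contains a unit.

Let a subscript $\varphi$ indicate that the right action of $P$ is twisted by $\varphi$. We have $A\cong A_\varphi$ as $(A,kP)$-bimodules, and hence $V^*\otimes D\cong V^*\otimes D_\varphi$ as $(D,kP)$-bimodules. Now $V\otimes V^*$ is the sum of $k$ and of modules induced from proper subgroups. The bimodule $D$ is indecomposable, since $D^P$ is local. It is not a summand of a bimodule induced from a proper subgroup, since $D(P)\ne0$. Tensoring with $V$ and applying the Krull–Schmidt theorem gives $D\cong D_\varphi$, which proves the claim.

The pairs $(x,\varphi)$, with $\varphi\in E$ and $x$ a unit in $D^\varphi$, form an extension of $E$ by $k^\times\times(1+J(D^P))$. By the Schur–Zassenhaus argument, it contains a central extension $\hat E'$ of $E$ by $k^\times$. We obtain a homomorphism of interior $P$-algebras
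$$h:C=k_*(P\rtimes\hat E')\longrightarrow D.\tag{3.2.1}$$
Let $d_\varphi\in D^\varphi$ be the image of a lift of $\varphi$ to $\hat E'$.

**3.3.** We claim that every $C$-linear map $f:W\to W'$ between simple $D$-modules is $D$-linear. Write $V\otimes W=iM$ and $V\otimes W'=iM'$, with $M$ and $M'$ simple $kGb$-modules. Extend $1\otimes f$ by zero on $(1-i)M$ and apply $\mathrm{Tr}_P^G$. The restriction of the result to $iM$ is $A$-linear, so
$$\sum_{g\in G/P}igi\,(1\otimes f)\,ig^{-1}i=1\otimes f'\tag{3.3.1}$$
for some $D$-linear map $f'$.

We compare the left side with $(1\otimes f)\sum_g igi\,g^{-1}i$, modulo proper traces. In both sums the cosets outside $N_G(P)$ contribute proper traces. By 2.2.2, so do the elements of $N_G(P)$ that induce an automorphism outside $E$.

If $g$ induces $\varphi\in E$, write $igi=a(s_\varphi\otimes d_\varphi)$ and $ig^{-1}i=(s_\varphi\otimes d_\varphi)^{-1}a'$, with $a,a'\in A^P$. Since $f$ commutes with $d_\varphi$, the two terms to be compared are $a(1\otimes f)a'$ and $(1\otimes f)aa'$. By 2.2.1 they differ by a proper trace.

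By 2.2.4, $\mathrm{Tr}_P^G(i)$ acts on $M$ as a nonzero scalar $\mu$. Thus $1\otimes(f'-\mu f)$ is a proper trace. Because $P$ acts trivially on $W$ and $W'$, the partial trace over $V$ kills proper traces. Since $p\nmid\dim V$, we get $f'=\mu f$, as claimed.

Hence the simple $D$-modules restrict to pairwise nonisomorphic simple modules of the semisimple algebra $k_*\hat E'$. So $k_*\hat E'$ maps onto $D/J(D)$.

**3.4.** Let $\mathfrak a$ be the augmentation ideal of $kP$. By hypothesis $D\mathfrak a\subseteq J(D)$. The image of $k_*\hat E'$ in $D/D\mathfrak a$ is fixed by $P$, so by 3.3 the surjection $D/D\mathfrak a\to D/J(D)$ splits over $kP$. Tensoring with $V$ and using 2.2.3, we see that it splits over $D$. Its kernel is the radical of $D/D\mathfrak a$, and must therefore vanish. Thus $D=h(C)+D\mathfrak a$, and $h$ is surjective by Nakayama's lemma.

**3.5.** By 2.2.1, the $kP$-module $V\otimes D$ is projective. So is $D$, which is a summand of $V^*\otimes V\otimes D$. Hence $D$ is a projective $C$-module.

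It follows that $\ker h$ annihilates the projective cover over $C$ of every simple $C$-module that it annihilates. The algebra $C$ is symmetric, and it is indecomposable because $E$ acts faithfully on $P$. So $\ker h$ annihilates every indecomposable projective $C$-module, and $h$ is injective. Thus $A\cong S\otimes C$, and $b$ is inertial by 2.3. ∎

**3.6.** We now prove Theorem 1.9. Choose a source idempotent $j\in(kNn)^P$ with $\mathrm{Br}_P(jb)\ne0$. By 2.3.1, $jkNj=S\otimes C_N$, where $S=\mathrm{End}_k(V)$ and $P$ acts trivially on the simple $C_N$-modules. Then $jkGbj=S\otimes D_1$, where $D_1$ is the centralizer of $S$. Simple $kG$-modules are semisimple over $kN$, so $P$ acts trivially on the simple $D_1$-modules.

Choose a primitive idempotent $i\in D_1^P$ with $\mathrm{Br}_P(i)\ne0$. Put $D=iD_1i$ and $A=ikGi=S\otimes D$. The algebra $A(P)\cong S(P)\otimes D(P)\cong D(P)$ is local. So all but one of the terms in a primitive decomposition of $i$ in $A^P$ are proper traces.

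An idempotent that is a proper trace acts as zero on a multiple of $V$. It therefore kills every simple $A$-module, and is zero. Hence $i$ is a source idempotent of $b$, and Proposition 3.1 applies. ∎

## 4. Blocks of groups of Lie type

From now on $p\ge7$.

**Lemma 4.1.** *If $W_{\mathbf H}(\mathbf K,\lambda)\ne1$, then the unipotent $d$-Harish-Chandra series of $(\mathbf K,\lambda)$ contains two characters with different degree polynomials.*

**Proof.** Series and degree polynomials factor over the $F$-simple components, so we may assume that $\mathbf H$ is simple. For the exceptional types and ${}^3D_4$, the assertion is read off from the series in [4, Tables 1 and 2] and the degrees in [9, §13.9].

In the classical types, the series consists of the $\beta$-sets or symbols obtained from a fixed core by adding $w\ge1$ hooks, or cohooks, of a fixed length $d'$ [13, Ch. 4]. Each addition raises one entry by $d'$. Fix a large number of entries. Up to a constant, the order of vanishing at $0$ of the degree polynomial is $\sum\min(x,y)$, summed over all pairs of entries.

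Raising a largest entry $w$ times leaves this sum unchanged, and no addition lowers it. If the top entry of some runner of the abacus is not a largest entry, raising it increases the sum. Otherwise $d'=1$, and either the type is $A$ or the core is degenerate. The relative Weyl group is then of type $A_{w-1}$ or $D_w$, so $w\ge2$. Raising the two largest entries once each increases the sum. ∎

**Proposition 4.2.** *In the situation of Theorem 2.6, if $\mathrm{IBr}(B)$ lies in one orbit of an admissible group $\Gamma$, then $B$ is nilpotent.*

**Proof.** The stabilizer $\Gamma_B$ is transitive on $\mathrm{IBr}(B)$, so its fixed space in $\mathbb Q\,\mathrm{IBr}(B)$ has dimension 1. The orbit sums of $\Gamma_B$ on the basic set $\mathcal B$ restrict to linearly independent elements of this space. Hence $\mathcal B$ is one orbit, and all its members have the same degree polynomial. By Lemma 4.1 and Theorem 2.6, the inertial quotient of $B$ is trivial. ∎

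**4.3.** Let $\mathbf G$ be simple and simply connected, in characteristic different from $p$. Let $F$ be a Steinberg endomorphism such that $G_0=\mathbf G^F$ is quasi-simple, and let $\pi:G_0\to L$ be a central quotient.

For the Suzuki and Ree groups put $\tilde{\mathbf G}=\mathbf G$. Otherwise fix a regular embedding $\mathbf G\le\tilde{\mathbf G}$ such that every automorphism of $G_0$ extends to a bijective endomorphism of $\tilde{\mathbf G}$ commuting with $F$ [24, §2]. In type $A$ we take $\mathrm{GL}_n$. The group $\tilde G=\tilde{\mathbf G}^F$ induces the inner-diagonal automorphisms of $L$. Since $p$ is good, the centralizers in $\mathbf G$ and $\tilde{\mathbf G}$ of abelian $p$-subgroups are Levi subgroups [8, Proposition 13.16]. Those in $\tilde{\mathbf G}$ have connected centre.

Let $c$ be a block of $L$ with abelian defect group $P_0$, and let $c_0$ be the block of $G_0$ with $\pi(c_0)=c$. The blocks of $\tilde G$ covering $c_0$ are twists of one another by linear characters.

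**Lemma 4.4.** *The blocks of $\tilde G$ covering $c_0$, and $c_0$ itself, have abelian defect groups.*

**Proof.** Let $\tilde D$ be a defect group of a covering block. Then $\tilde D\cap G_0$ is a central extension of a group isomorphic to $P_0$. If $p\nmid|Z(G_0)|$, then $\tilde D=(\tilde D\cap G_0)Z(\tilde G)_p$ is abelian.

Otherwise $\tilde G=\mathrm{GL}_n^\epsilon(q)$ with $p\mid q-\epsilon$. By [2], $\tilde D$ is a Sylow subgroup of a centralizer $\prod_j\mathrm{GL}_{m_j}^{\epsilon_j}(q_j)$, with $p\mid q_j-\epsilon_j$. If some $m_j\ge p$, then $\tilde D\cap G_0$ contains a Sylow subgroup of $\mathrm{SL}_p^{\epsilon_j}(q_j)$. This has class at least $p-1>2$, which is impossible. So all $m_j<p$, and $\tilde D$ is abelian. ∎

**Lemma 4.5.** *Assume that $c$ is not nilpotent. In a finite group containing $L$, let $P$ be an abelian $p$-subgroup that normalizes $L$ and $c$, with $P\cap L=P_0$ and $\mathrm{Br}_P(c)\ne0$. Then $P$ induces inner-diagonal automorphisms on $L$.*

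**Proof.** The action of $P$ lifts to $G_0$. Let $D_0$ be the Sylow $p$-subgroup of $\pi^{-1}(P_0)$; it is a defect group of $c_0$. Some $p'$-element in the support of $c$ is fixed by $P$. Its $p'$-preimages lie in the support of $c_0$ and centralize $D_0$. Their number is prime to $p$, so one of them is fixed by $P$. Hence $P$ stabilizes a maximal Brauer pair $(D_0,e_0)$ of $c_0$.

Put $N_0=N_{G_0}(D_0,e_0)$ and $Q=[D_0,N_0]$. The group $N_0$ acts on the abelian group $D_0$ through a nontrivial $p'$-group, so $Q\ne1$ and $Q\cap Z(G_0)=1$. Since $P$ normalizes $Q$ and $[D_0,P]\le Z(G_0)$, it centralizes $Q$.

Let $\mathbf M=C_{\mathbf G}(Q)$ and $\mathbf S=Z(\mathbf M)^\circ$. The group $N_0$ acts on the $p$-torsion subgroup $\mathbf S_p$ through a $p'$-group. Thus
$$\mathbf S_p=T\times C_{\mathbf S_p}(N_0),\qquad\text{where }T=[\mathbf S_p,N_0].$$
We have $Q\le\mathbf S$, because $Z(\mathbf M)=Z(\mathbf G)\mathbf S$ and $Q=[Q,N_0]$. We also have $\mathbf S_p^F\le D_0$, because $D_0$ is a defect group of a block of $\mathbf M^F$. Therefore $T^F=Q$.

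Suppose that the lemma fails. By the structure of $\mathrm{Aut}(G_0)$ [14, §2.5], some element of $P$ acts as $\sigma=\mathrm{ad}(g)\circ F_1$, where $g\in\mathbf G$ and $F_1$ is a Steinberg endomorphism with $F_1^p=F$. Then $\sigma^p=\mathrm{ad}(x)\circ F$ for some $x\in\mathbf G$. Both $\sigma$ and $F$ fix $Q$ pointwise, so $x\in\mathbf M$, and $\sigma^p=F$ on $\mathbf S$.

The map $\sigma$ preserves the above decomposition of $\mathbf S_p$. Take $a\in Q$ of order $p$. By the Lang–Steinberg theorem, there is $y\in T$ with $\sigma(y)=ya$. Then $F(y)=ya^p=y$, so $y\in Q$ and $\sigma(y)=y$. This is a contradiction. ∎

## 5. The components of a reduced block

**5.1.** In this section $b$ is reduced and satisfies the hypothesis of Theorem 1.5. Let $L$ be a component of $G$, and let $c$ be the block of $L$ under the block of $F^*(G)$ covered by $b$. It has defect group $P_0=P\cap L$.

The block $c$ is not nilpotent, since otherwise $b$ would cover a nilpotent block of the normal closure of $L$. In particular $P_0\not\le Z(L)$. Every element of $G$ that centralizes $P_0$ therefore normalizes $L$. So $P$ normalizes $L$ and $c$, and $e\,\mathrm{Br}_P(c)=e$.

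**5.2.** Let $\pi:L^0\to L$ be either the identity, or the map $G_0\to L$ of 4.3 in a case where $P$ induces inner-diagonal automorphisms. Let $c^0$ be the block with $\pi(c^0)=c$. Since $P$ centralizes $\ker\pi$, a $p'$-element of $L^0$ is fixed by $P$ if and only if its image is. Block idempotents are supported on $p'$-elements, so on them $\pi$ commutes with $\mathrm{Br}_P$.

We can therefore choose a block $f$ of $C_{L^0}(P)$ with $\mathrm{Br}_P(c^0)f=f$ and $\pi(f)e\ne0$. For $R\le P$, let $f_R$ be the unique $P$-stable block of $C_{L^0}(R)$ with $\mathrm{Br}_P(f_R)f=f$.

**Lemma 5.3.** *If $C_P(L)\le R\le P$ and $P/R$ is cyclic, then $e_R$ is nilpotent and covers $\pi(f_R)$. In particular, the simple modules of $f_R$ are conjugate under $C_G(R)$.*

**Proof.** The block $e_R$ is nilpotent by 2.1, since $E$ has no reflection. The group $R$ contains $P\cap L'$ for every component $L'\ne L$. So $C_G(R)$ normalizes all these components, and hence also $L$. Thus $\pi(C_{L^0}(R))$ is normal in $C_G(R)$. We have
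$$\mathrm{Br}_P\big(\pi(f_R)e_R\big)\,\pi(f)e=\pi(f)e\ne0,$$
so $e_R$ covers $\pi(f_R)$. The last assertion follows from Clifford's theorem, as $e_R$ has only one simple module. ∎

**5.4.** The group $L$ is not of Lie type in characteristic $p$. Suppose it is. Then $P_0$ is a Sylow subgroup of $L$ [16], so $L/Z(L)\cong\mathrm{PSL}_2(p^n)$. An automorphism of $L$ that centralizes $P_0$ is induced by an element of $P_0$. Hence $P=P_0\times C_P(L)$ and $C_G(P)=P_0\times U$, where $U$ centralizes $L$ and $e\in kU$. A generator of a split torus normalizing $P_0$ then normalizes $(P,e)$ and induces a half Singer cycle. This contradicts the hypothesis.

We call $L$ *generic* if it is as in 4.3, is not a Suzuki or Ree group, and $L/Z(L)$ has no exceptional Schur multiplier. For groups with several Lie structures we fix one.

**Proposition 5.5.** *If $L$ is generic, then $P$ acts on $L$ through an abelian $p$-subgroup $\tilde P$ of $\tilde G$, and the blocks of $\tilde G$ covering $c_0$ are nilpotent.*

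**Proof.** By Lemma 4.5, $P$ induces inner-diagonal automorphisms, so we may apply 5.2 with $L^0=G_0$. Let $\tilde P$ be the Sylow $p$-subgroup of the preimage in $\tilde G$ of the image of $P$ in $\mathrm{Aut}(L)$. Choose a block $\tilde e$ of $C_{\tilde G}(\tilde P)$ covering $f$. Then $(\tilde P,\tilde e)$ is a Brauer pair of a block $\tilde c$ covering $c_0$. It lies in a maximal pair with first term $\tilde D$, and $\tilde D$ is abelian by Lemma 4.4.

Suppose that $\tilde c$ is not nilpotent. By Theorem 2.6, its inertial quotient contains a reflection $r$ of $\tilde D$. Put $\tilde R=C_{\tilde P}(r)$, and let $R$ consist of the elements of $P$ that act on $L$ like elements of $\tilde R$. Then $C_P(L)\le R$, and $P/R\cong\tilde P/\tilde R$ is cyclic.

Put $\tilde{\mathbf M}=C_{\tilde{\mathbf G}}(\tilde R)$, $\tilde M=\tilde{\mathbf M}^F$ and $M=\tilde M\cap G_0=C_{G_0}(R)$. Let $B$ be the block of $\tilde M$ with $(\tilde R,B)\le(\tilde P,\tilde e)$. Its defect group is $\tilde D$ and its inertial quotient contains $r$, so $B$ is not nilpotent. It covers $f_R$, because $\mathrm{Br}_{\tilde P}(Bf_R)\tilde ef=\tilde ef\ne0$.

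Each element of $C_G(R)$ acts on $G_0$ through a bijective endomorphism of $\tilde{\mathbf G}$ commuting with $F$. This endomorphism centralizes $\tilde R$ modulo $Z(\tilde G)$, so it stabilizes $\tilde R$ and $\tilde{\mathbf M}$.

Every simple module of $B$ lies over a simple module of $f_R$, and the latter are conjugate under $C_G(R)$ by Lemma 5.3. Since $\tilde M/M$ is abelian, two simple $k\tilde M$-modules over the same simple $kM$-module differ by a linear character of $\tilde M/M$. Hence $\mathrm{IBr}(B)$ lies in one orbit of an admissible group. This contradicts Proposition 4.2. ∎

**Proposition 5.6.** *If $L$ is not generic, then $P=P_0\times C_P(L)$, the group $P_0$ is cyclic, and $c$ is inertial.*

The proof occupies 5.7–5.10.

**5.7.** By 5.4, the group $L/Z(L)$ is alternating, sporadic, a Suzuki or Ree group, the Tits group, or a group with exceptional multiplier. In all these cases $p\nmid|Z(L)|$. Moreover $P$ induces inner automorphisms: either $p\nmid|\mathrm{Out}(L)|$, or Lemma 4.5 applies to a Suzuki or Ree group.

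The $p$-subgroup of $L$ that induces these automorphisms contains $P_0$, and its Brauer map does not kill $c$. So it equals $P_0$, and $P=P_0\times C_P(L)$.

We apply 5.2 with $L^0=L$, so that $(P_0,f)$ is a maximal Brauer pair of $c$. If $P_0$ is cyclic, Lemma 5.3 with $R=C_P(L)$ shows that a nilpotent block covers $c$. Then $c$ is inertial by 2.3.2.

Assume from now on that $P_0$ is not cyclic. For $R_0\le P_0$ with $P_0/R_0$ cyclic, Lemma 5.3 applied to $R_0\times C_P(L)$ has two consequences.

- **5.7.1.** *If $Y$ is a characteristic subgroup of $C_L(R_0)$, then the simple modules of a block of $Y$ covered by $f_{R_0}$ all have the same dimension.*
- **5.7.2.** *The order of every reflection $g$ in the inertial quotient of $c$ divides $|\mathrm{Out}(L)|$.*

The first is Clifford's theorem. For the second, take $R_0=C_{P_0}(g)$. By 2.1, the order of $g$ divides the number of simple modules of $f_{R_0}$. These modules form one orbit, on which the elements inducing inner automorphisms of $L$ act trivially.

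Since $p\ge7$ and $P_0$ is not cyclic, the group orders leave the following cases: alternating groups, the groups ${}^2F_4(q)$ with $q\ge8$, and the finitely many groups in 5.10.

**5.8.** Let $L/Z(L)$ be the alternating group of degree $n$. Then $P_0$ is generated by lifts of $w\ge2$ disjoint $p$-cycles (see [5] for the double covers), and $|\mathrm{Out}(L)|=2$. The group $C_L(P_0)$ is the direct product of $P_0$ and the preimage $U$ of the alternating group on the remaining points.

There is an even permutation of order $(p-1)/2\ge3$ that normalizes one of the cycles and moves no point outside its support. Its lifts centralize $U$, and so they fix $f$. They induce a reflection of order $(p-1)/2$, contrary to 5.7.2.

**5.9.** Let $L={}^2F_4(q)$. We use the local structure described in [22] and [29]. A noncyclic $p$-subgroup has as its centralizer a maximal torus $T\cong C_m\times C_m$, with $m=q\pm1$ or $m=q\pm\sqrt{2q}+1$, and $T_p$ is a Sylow subgroup. Hence $P_0=T_p$, and $f$ corresponds to a character $\theta$ of $T_{p'}$.

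The inertial quotient of $c$ is the stabilizer of $\theta$ in $N_L(T)/T$, and it is nontrivial. By duality, it is the relative Weyl group of a torus in the connected centralizer of a semisimple element. The list of these centralizers shows that it contains a reflection $g$.

For $R_0=C_{P_0}(g)$ we have $C_L(R_0)=C_m\times Y$, where $Y$ is $\mathrm{SL}_2(q)$ or ${}^2B_2(q)$, and $T\cap Y=[T,g]$. As $g$ fixes $\theta$, this character is trivial on $T_{p'}\cap Y$. So $f_{R_0}$ covers the principal block of $Y$, which has a nontrivial simple module. This contradicts 5.7.1.

**5.10.** For the remaining groups we use the centralizers of $p$-elements given in [10] and [14, Table 5.3]. For every $x\in P_0$, the group $C_L(x)$ has a block with defect group $P_0$. Hence $O_p(C_L(x))\le P_0$ is abelian.

*(a) $He$, $O'N$, $Fi_{24}'$ for $p=7$; $J_4$ for $p=11$; the Monster for $p=13$.* A Sylow subgroup is extraspecial of order $p^3$, and it is normal in the centralizer of its centre. Every noncyclic subgroup contains that centre. So these groups and their covers have no noncyclic abelian defect groups.

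*(b) $Co_1$, $Th$, $F_4(2)$, ${}^2E_6(2)$ for $p=7$; the Monster for $p=11$.* Here $P_0$ is a Sylow subgroup, of order $p^2$. It contains an element $x$ whose centralizer in $L/Z(L)$ is $7\times\mathrm{PSL}_2(7)$, respectively $11\times M_{12}$. The last term $Y$ of the derived series of $C_L(x)$ is $\mathrm{PSL}_2(7)$, $\mathrm{SL}_2(7)$ or $M_{12}$. Each block of $Y$ of positive defect has simple modules of different dimensions, contrary to 5.7.1.

*(c) The Baby Monster for $p=7$.* Again $|P_0|=p^2$. For $1\ne x\in P_0$, the centralizer of $x$ in $L/Z(L)$ is $7\times2^2.\mathrm{PSL}_3(4).2$. The Sylow normalizer in $\mathrm{PSL}_3(4)$ is $7{:}3$, which yields an element $g$ of order 3 acting on $P_0$ as a reflection. We have $C_L(P_0)=P_0\times U$ for a 2-group $U$. The element $g$ centralizes $U\cap O_2(C_L(x))$, which has index at most 2 in $U$. So $g$ centralizes $U$ and fixes $f$. Since $\mathrm{Out}(L)=1$, this contradicts 5.7.2.

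*(d) The Monster for $p=7$.* Let $x\in P_0$ have order 7. Its centralizer cannot be $7^{1+4}{:}2A_7$, so it is $\langle x\rangle\times He$. By (a), $P_0=\langle x\rangle\times\langle y\rangle$, where $\langle y\rangle$ is a defect group of order 7 of a block of $He$. Then $O_7(C_{He}(y))=\langle y\rangle$, which forces $N_{He}(\langle y\rangle)=7{:}3\times\mathrm{PSL}_2(7)$. We again obtain a reflection of order 3, while $\mathrm{Out}(L)=1$. This contradicts 5.7.2 and completes the proof of Proposition 5.6. ∎

## 6. A subnormal subgroup containing the defect group: the proof of Theorem 1.5

**6.1.** By 2.3 and 2.4, we may assume that $b$ is reduced. Then $O_{p'}(G)$ is central and $O_p(G)\le P$. Let $L_1,\dots,L_t$ be the components of $G$, with blocks $c_1,\dots,c_t$ as in 5.1.

Let $K$ be the group of elements of $G$ that centralize $O_p(G)$, normalize every $L_j$, and induce inner-diagonal automorphisms on the generic components and inner automorphisms on the others. It is normal in $G$, and it contains $P$ by Propositions 5.5 and 5.6. Since $C_G(F^*(G))\le F^*(G)$, the quotient $K/F^*(G)$ is abelian. Hence
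$$N=F^*(G)P\tag{6.1.1}$$
is subnormal in $G$.

Let $n$ be the block of $F^*(G)$ covered by $b$. It is $G$-stable, it has defect group $P\cap F^*(G)$, and $nb=b$. As $N/F^*(G)$ is a $p$-group, $n$ is also a block of $N$, with defect group $P$. By Theorem 1.9, it suffices to show that this block of $N$ is inertial.

**6.2.** If $L_j$ is generic, let $H_j^0\le H_j$ be the groups $G_0\le\tilde G$ attached to it. Otherwise put $H_j^0=H_j=L_j$. Set $H=\prod_jH_j$ and $H^0=\prod_jH_j^0$, and let $\pi:H^0\to L_1\cdots L_t$ be the natural map. Define
$$\hat N=\{(x,y)\in N\times H: x\text{ and }y\text{ induce the same automorphism of every }L_j\}.$$
This is a central extension of $N$ by $Z(H)$. It has the normal subgroup $\Delta=\{(\pi(y),y):y\in H^0\}$, isomorphic to $H^0$.

By Propositions 5.5 and 5.6, $P$ acts on the components through an abelian subgroup of $H$. The Fitting subgroup of $G$ is central in $N$. Hence $\hat N$ is the product of $\Delta$ and an abelian subgroup, and $X=\hat N/\Delta$ is abelian.

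The natural map $\hat N\to H\times X$ is injective. Its image contains $H^0\times1$, which contains the derived subgroup of $H\times X$. So we may regard $\hat N$ as a normal subgroup of $H\times X$.

**6.3.** Let $\hat n$ be the block of $\hat N$ that maps onto $n$. It covers the block of $H^0$ lifting $c_1\otimes\cdots\otimes c_t$. A block of $H\times X$ covering $\hat n$ is therefore a tensor product of three kinds of factor:

- nilpotent blocks, for the generic components, by Proposition 5.5;
- inertial blocks, for the other components, by Proposition 5.6;
- a block of the abelian group $X$.

Such a block is inertial. By 2.3.2, $\hat n$ is inertial, and by 2.3 so is its central quotient $n$. This proves Theorem 1.5. ∎

**6.4.** It remains to prove Corollary 1.6. A reflection has nontrivial determinant on $P/\Phi(P)$. The determinant of a half Singer cycle is a norm that generates the squares of $\mathbb F_p^\times$, so it is nontrivial too. This settles case 1.

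In cases 2 and 3 we have $[P,g]=[P,E]$ for every nontrivial $g\in E$, so there is no reflection. A half Singer cycle would have just two orbits on the nontrivial elements of $[P,E]$, which is impossible in case 2. Its order would be $(p^m-1)/2$ with $m\ge2$. This is a proper multiple of $(p-1)/2\ge3$, which is impossible in case 3.

Finally, if $[P,E]$ is cyclic, then $b$ has a cyclic hyperfocal subgroup, and Broué's conjecture holds by the theorem of Hu, Zhang and Zhou recalled in 1.2. ∎

## References

[1] J. An and C. W. Eaton, *Morita equivalence classes of blocks with extraspecial defect groups $p_+^{1+2}$*, arXiv:2310.02150.

[2] M. Broué, *Les $\ell$-blocs des groupes $GL(n,q)$ et $U(n,q^2)$ et leurs structures locales*, Astérisque 133–134 (1986).

[3] M. Broué, *Isométries parfaites, types de blocs, catégories dérivées*, Astérisque 181–182 (1990).

[4] M. Broué, G. Malle and J. Michel, *Generic blocks of finite reductive groups*, Astérisque 212 (1993).

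[5] M. Cabanes, *Local structure of the $p$-blocks of $\tilde S_n$*, Math. Z. 198 (1988).

[6] M. Cabanes and M. Enguehard, *On unipotent blocks and their ordinary characters*, Invent. Math. 117 (1994).

[7] M. Cabanes and M. Enguehard, *On blocks of finite reductive groups and twisted induction*, Adv. Math. 145 (1999).

[8] M. Cabanes and M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge University Press, 2004.

[9] R. W. Carter, *Finite Groups of Lie Type*, Wiley, 1985.

[10] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, *Atlas of Finite Groups*, Oxford University Press, 1985.

[11] M. Enguehard, *Vers une décomposition de Jordan des blocs des groupes réductifs finis*, J. Algebra 319 (2008).

[12] M. Geck and G. Hiss, *Basic sets of Brauer characters of finite groups of Lie type*, J. reine angew. Math. 418 (1991).

[13] M. Geck and G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge University Press, 2020.

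[14] D. Gorenstein, R. Lyons and R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, Amer. Math. Soc., 1998.

[15] X. Hu, K. Zhang and Y. Zhou, *Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks*, arXiv:2602.20613.

[16] J. E. Humphreys, *Defect groups for finite groups of Lie type*, Math. Z. 119 (1971).

[17] F. Jiang, K. Zhang and Y. Zhou, *Blocks with a single automorphism orbit of irreducible Brauer characters*, arXiv:2604.09161.

[18] R. Kessar and M. Linckelmann, *Descent of equivalences and character bijections*, in *Geometric and Topological Aspects of the Representation Theory of Finite Groups*, Springer, 2018.

[19] R. Kessar and G. Malle, *Quasi-isolated blocks and Brauer's height zero conjecture*, Ann. of Math. 178 (2013).

[20] B. Külshammer, *Morita equivalent blocks in Clifford theory of finite groups*, Astérisque 181–182 (1990).

[21] M. Linckelmann, *The Block Theory of Finite Group Algebras II*, Cambridge University Press, 2018.

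[22] G. Malle, *The maximal subgroups of ${}^2F_4(q^2)$*, J. Algebra 139 (1991).

[23] G. Malle and G. Navarro, *Blocks with equal height zero degrees*, Trans. Amer. Math. Soc. 363 (2011).

[24] G. Malle and B. Späth, *Characters of odd degree*, Ann. of Math. 184 (2016).

[25] L. Puig, *Une correspondance de modules entre les blocks à groupes de défaut abéliens*, Geom. Dedicata 37 (1991).

[26] L. Puig, *On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks*, Birkhäuser, 1999.

[27] L. Puig, *Nilpotent extensions of blocks*, Math. Z. 269 (2011).

[28] L. Puig and Y. Zhou, *On blocks with trivial source simple modules*, arXiv preprint, April 2010.

[29] K. Shinoda, *The conjugacy classes of the finite Ree groups of type $(F_4)$*, J. Fac. Sci. Univ. Tokyo 22 (1975).

[30] S. D. Smith and A. P. Tyrer, *On finite groups with a certain Sylow normalizer I, II*, J. Algebra 26 (1973).

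[31] Y. Usami, *On $p$-blocks with abelian defect groups and inertial index 2 or 3, I*, J. Algebra 119 (1988).

[32] Q. Zhou and K. Zhang, *2-blocks with abelian defect groups and inertial quotient of prime order*, arXiv:2604.09974.

[33] Y. Zhou, *On the $p'$-extensions of inertial blocks*, Proc. Amer. Math. Soc. 144 (2016).

**Abstract.** For $p\ge7$, we prove that a $p$-block with an abelian defect group is basically Morita equivalent to its Brauer correspondent unless its inertial quotient contains a reflection or a half Singer cycle. For these primes, Broué's conjecture follows whenever the inertial quotient acts with determinant one or has prime order.
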